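\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1.06in]{geometry}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}

\title[The sharp rank threshold in Milnor's conjecture]
{The Sharp Rank Threshold in Milnor's Conjecture on Fundamental Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

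\begin{abstract}
We prove that the fundamental group of a complete $n$-manifold with nonnegative Ricci curvature is finitely generated whenever it contains an abelian subgroup of virtual rank $n-2$. The example of Wu and Yan shows that this threshold is optimal for every $n\ge4$. For $n=3$ we recover Milnor's conjecture. For $n=4$ we deduce that every infinitely generated fundamental group is, up to finite index, a subgroup of $\Q$ or of $\Q/\Z$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1968 Milnor asked whether a complete manifold with $\Ric\ge0$ must have a finitely generated fundamental group \cite{Milnor}. Wilking showed that it is enough to decide this for abelian groups \cite{Wilking}. By the Margulis lemma of Kapovitch--Wilking \cite{KW}, the fundamental group is always virtually nilpotent, of rank bounded in terms of the dimension.

The answer is affirmative in dimension three, by work of Schoen--Yau \cite{SY}, Liu \cite{Liu} and Pan \cite{Pan3}. In higher dimensions the positive results typically assume something about the geometry at infinity: Euclidean volume growth \cite{Li,Anderson}, small diameter growth \cite{Sormani}, or a condition on the asymptotic cones or the volume growth of the universal cover; see \cite{PanStab,Huang} and the references there.

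The answer is negative in all dimensions $n\ge4$. Bru\`e, Naber and Semola found counterexamples in dimensions seven and six \cite{BNS7,BNS6}. Wu and Yan \cite{WY} then realized the Pr\"ufer group $C_{2^\infty}$ in dimension four, and all subgroups of $\Q/\Z$ in dimension five. This raises the question of how large an infinitely generated fundamental group can be in a given dimension. We answer it for the following notion of size.

\begin{definition}
An abelian group is \emph{$(m,N)$-large} if it has a subgroup isomorphic to
\[
 \Z^a\times(\Z/N'\Z)^b,\qquad a+b=m,\quad N'\ge N .
\]
Its \emph{virtual rank} is the supremum of those $m$ for which it is $(m,N)$-large for every $N$.
\end{definition}

The virtual rank does not change on passing to a subgroup of finite index. The groups $\Z$, $\Q$, $C_{p^\infty}$, $\Q/\Z$ and $\bigoplus_p\Z/p\Z$ all have virtual rank one, and $\Q^a\times(\Q/\Z)^b$ has virtual rank $a+b$.

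Our main result requires no assumption on the metric beyond the sign of the Ricci curvature.

\begin{theorem}\label{thm:main}
Let $M$ be a complete Riemannian manifold of dimension $n\ge3$ with $\Ric\ge0$. If $\pi_1(M)$ contains an abelian subgroup of virtual rank at least $n-2$, then $\pi_1(M)$ is finitely generated.
\end{theorem}

The bound is optimal for every $n\ge4$. Indeed, the product of the four-manifold of \cite[Theorem 1.2]{WY} with a flat torus $T^{n-4}$ has $\Ric\ge0$, and its fundamental group $C_{2^\infty}\times\Z^{n-4}$ has virtual rank $n-3$.

In dimension four the theorem leaves only groups of rank one.

\begin{theorem}\label{thm:four}
Let $M$ be a complete four-manifold with $\Ric\ge0$. Then $\pi_1(M)$ has a subgroup of finite index which is isomorphic either to $\Z^k$, with $0\le k\le4$, or to a subgroup of $\Q$ or of $\Q/\Z$.
\end{theorem}

Thus groups such as $C_{2^\infty}\times C_{2^\infty}$, $C_{2^\infty}\times\Z$ and $\Q\times\Z$ do not occur in dimension four, although the second occurs in dimension five. Theorem~\ref{thm:four} also answers, in dimension four, the question in \cite{BNSFY} of whether $\pi_1(M)$ has a normal abelian subgroup with finitely generated quotient.

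\begin{corollary}\label{cor:three}
Let $M^n$ be complete with $\Ric\ge0$. If $n=3$, or if $n\ge4$ and $b_1(M)\ge n-2$, then $\pi_1(M)$ is finitely generated.
\end{corollary}

The case $n=3$ is of course known. Here it appears as the first instance of a statement valid in all dimensions, and its proof uses neither minimal surfaces nor three-manifold topology.

One step of the argument is a finite generation criterion with no hypothesis on the group.

\begin{theorem}\label{thm:constant}
Let $M$ be complete and noncompact with $\Ric\ge0$. If all asymptotic cones of $M$ have the same dimension, then $\pi_1(M)$ is finitely generated. In particular, this holds if $M$ has a unique asymptotic cone.
\end{theorem}

Dimension is meant in the sense of Colding--Naber; see Section~\ref{sec:limits}. The extreme cases, of dimension $n$ and of dimension one, are related to the theorems of Li and Anderson and of Sormani.

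\subsection{Sketch of the proof}

We may assume that $M$ is oriented and $\pi_1(M)$ is abelian. Suppose that $\pi_1(M)$ is infinitely generated and has virtual rank at least $n-2$.

\emph{Step 1: the fiber.} Near a regular point of a $k$-dimensional limit, the short loops generate a group of rank at most $n-k$, up to bounded index. In the case of equality, the collapsed fiber behaves like a torus for cup products of classes of degree one (Proposition~\ref{prop:fiber}). It follows that the asymptotic cones of $M$ have dimension at most two, and that over a two-dimensional limit the fiber does not bound.

\emph{Step 2: the necks.} By Theorem~\ref{thm:constant}, cones of dimensions one and two both occur. So there are long annuli in $M$ that start as extremely thin necks and open up to a definite angle. At the scale of its own width, such a neck looks like $\R\times K$ with $K$ a circle or an interval. An interval would make the fiber bound. Hence $K$ is a circle, and the whole annulus has an infinite cyclic cover.

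\emph{Step 3: a circular neck cannot open.} In the cyclic cover one can pass cheaply from sheet to sheet by walking down to the thin end. A point near the wide end therefore sees very many sheets along minimizing geodesics that avoid the boundary. This contradicts the Bishop--Gromov inequality (Proposition~\ref{prop:open}).

\subsection{Comparison with earlier work}

The construction of Wu and Yan depends on opening a neck. They start from a thin neck with cross-section $\mathbb S^1\times\mathbb S^2$ and stretch $\mathbb S^2$, following Perelman, until the cross-section is close to a long interval. The fiber over an interior point is a two-torus, one circle of which dies at the endpoints. Our proof shows that this spare circle is necessary. In rank $n-2$ the fundamental group occupies every direction of the fiber, and none can die.

The choice of generic points and the iterated rescaling in Section~\ref{sec:fiber} follow Kapovitch--Wilking \cite{KW}. Related rigidity for fibers of maximal torsion-free rank was proved by Naber--Zhang \cite{NZ}. We must allow torsion, and for that reason we work with homology classes rather than fibrations. Sorting asymptotic cones by their dimension is the strategy of Pan \cite{Pan3}, and the reduction to abelian groups is a variant of Wilking's \cite{Wilking}. Step~3 adapts Anderson's counting argument \cite{Anderson} to the cover of an annulus.

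\begin{remark}
We do not decide which infinitely generated subgroups of $\Q$ and $\Q/\Z$ occur in dimension four. In particular, the question of Wu and Yan whether all subgroups of $\Q/\Z$ occur remains open. Theorem~\ref{thm:four} shows that an affirmative answer would classify the four-dimensional torsion fundamental groups up to finite index.
\end{remark}

\subsection*{Organization of the paper}
Section~\ref{sec:limits} collects the results on limit spaces that we use. Section~\ref{sec:fiber} studies the collapsed fiber, and Section~\ref{sec:constant} proves Theorem~\ref{thm:constant}. Section~\ref{sec:necks} treats the necks. The remaining theorems are proved in Section~\ref{sec:proofs}.

\section{Limit spaces and flat pairs}\label{sec:limits}

Fix $n\ge3$. The letters $M$ and $M_i$ denote connected complete $n$-manifolds with $\Ric\ge0$. A \emph{limit space} is a pointed Gromov--Hausdorff limit of such manifolds, equipped with a renormalized limit measure. An \emph{asymptotic cone} of $M$ is a limit of $(s_i^{-1}M,p)$ with $s_i\to\infty$. We pass to subsequences without changing notation, and \emph{bounded} means bounded independently of $i$.

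We use the following known facts.

\begin{enumerate}[label=\textup{(L\arabic*)},leftmargin=3em]
\item\label{L1} Each limit space $X$ has a \emph{dimension} $k\le n$: almost every point is \emph{regular}, meaning that all its tangent cones are $\R^k$. Almost every pair of points is joined by a geodesic consisting of regular points, along which the convergence to $\R^k$ is uniform \cite[Theorems 1.1, 1.18, 1.20 and Appendix A]{CN}. If $X=\R^j\times K$, then $K$ is an $\mathrm{RCD}(0,n)$ space \cite{Gigli} of dimension $k-j$ in the same sense \cite{BS}. In dimension zero such a space is a point. In dimension one it is a line, a half-line, a circle or an interval \cite{KL}.

\item\label{L2} Dimension is lower semicontinuous under convergence of limit spaces \cite{Kitabeppu}.

\item\label{L3} Let $\Lambda$ be a closed group of isometries of a limit space $Y$, with $Y/\Lambda=\R^k\times K$ and $K$ compact. Then $Y=\R^k\times\R^a\times K'$ with $K'$ compact. The group acts trivially on $\R^k$ and preserves the splitting. This follows from the splitting theorem \cite{CC96} by the argument of Cheeger--Gromoll; see \cite{FY,KW}, to which we also refer for equivariant convergence.

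\item\label{L4} For every $\eps>0$ there is $\delta>0$ with the following property. Suppose that a ball $B_{1/\delta}(x)$ in a limit space is $\delta$-close to the corresponding ball in $\R^k$. Then for all $y$ in a subset of $B_1(x)$ of positive measure, and for all $t\le1$, the ball $B_{t/\eps}(y)$ is $\eps t$-close to a ball in some product $\R^k\times Z$. This is the propagation of splitting maps; see \cite{CC96}, \cite[Lemma 2.1]{KW} and \cite{BPS}.

\item\label{L5} If $(M_i,p_i)\to(\R^n,0)$, then on balls of fixed radius the Gromov--Hausdorff approximations can be taken to be homeomorphisms onto their images \cite[Appendix 1]{CC97}.
\end{enumerate}

\begin{lemma}\label{lem:cut}
If a point $o$ disconnects a limit space $X$, then $\dim X=1$.
\end{lemma}

\begin{proof}
By \ref{L1}, the point $o$ is regular and lies on a geodesic joining two different components of $X\setminus\{o\}$. Suppose that $\dim X=k\ge2$. Since $B_{10t}(o)$ is close to a ball in $\R^k$ for small $t$, the two points of this geodesic at distance $t$ from $o$ are joined by a chain of short geodesics missing $o$. This is a contradiction.
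\end{proof}

We will apply the lemma as follows. Suppose that closed sets $\Sigma_i\subset M_i$ converge to a point $o$, and that each $\Sigma_i$ separates two points whose limits are different from $o$. Then $o$ disconnects the limit.

For a point $\tilde x$ of the universal cover $\widetilde M$, let
\[
 G(\tilde x,t)=\langle g\in\pi_1(M): d(\tilde x,g\tilde x)\le t\rangle .
\]
This group is finitely generated. When $\pi_1(M)$ is abelian it depends only on the image $x\in M$, and we write $G(x,t)$. It then contains the image of $\pi_1(B_{t/3}(x))$. Elements of distinct left cosets of $G(\tilde x,t)$ send $\tilde x$ to points more than $t$ apart. By the Bishop--Gromov inequality,
\begin{equation}\label{eq:cosets}
 \#\bigl\{gG(\tilde x,t): d(\tilde x,g\tilde x)\le R\bigr\}\le(1+2R/t)^n .
\end{equation}

\begin{definition}
A pair $(x,t)$, where $x$ is a point and $t>0$, is \emph{$(k,\eps)$-flat} if the pointed Gromov--Hausdorff distance from $B_{t/\eps}(x)$ to the ball of radius $t/\eps$ in $\R^k$ is less than $\eps t$. Two pairs are \emph{adjacent} if $d(x,x')<\min\{t,t'\}$ and $t/2<t'<2t$. A \emph{chain} is a finite sequence of pairs in which consecutive members are adjacent.
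\end{definition}

Fix small constants $0<\eps_*\ll\delta_*\ll1$ depending only on $n$. A \emph{chart} for a $(k,\eps_*)$-flat pair $(x,t)$ in $M$ is a smooth map $u:B_{100t}(x)\to\R^k$ that is a pointed $\delta_*t$-approximation to the Euclidean ball. Charts exist, by a partition of unity. If $M$ is oriented and $v$ is a regular value with $|v|<t/2$, then $u^{-1}(v)$ is a closed oriented $(n-k)$-dimensional submanifold of $B_t(x)$. We call it a \emph{fiber cycle} of $(x,t)$.

\begin{lemma}\label{lem:flat}
Let $(x,t)$ and $(x',t')$ be adjacent $(k,\eps_*)$-flat pairs in $M$, with lifts satisfying $d(\tilde x,\tilde x')=d(x,x')$. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $G(\tilde x,100t)=G(\tilde x,t)=G(\tilde x',t')$;
\item if $M$ is oriented, any two fiber cycles of these pairs are homologous, up to sign, in $B_{10t}(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first equality in (i) is a form of the gap lemma of \cite{KW}. If it failed for every $\eps_*$, there would be counterexamples with $t=1$ and $(M_i,x_i)\to\R^k$. By \ref{L3}, the universal covers converge to a product $\R^k\times Z$ in which the orbit of the base point is the geodesic space $\{0\}\times Z$. Let $g$ move $\tilde x_i$ by at most $100$. For large $i$, the points $\tilde x_i$ and $g\tilde x_i$ are joined by a sequence of orbit points with steps at most $1$. Hence $g\in G(\tilde x_i,1)$, a contradiction. The second equality follows from the first, because $G(\tilde x',t')\subset G(\tilde x,4t)$, and symmetrically.

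For (ii), two charts differ on $B_{10t}(x)$ by an isometry of $\R^k$ and an error less than $t/100$. Apply the isometry, use the straight-line homotopy, and move one regular value to the other along a segment. The preimage gives a compact cobordism in $B_{10t}(x)$.
\end{proof}

If $w$ is a regular point of a $k$-dimensional limit space, we call $\tau>0$ a \emph{flat radius} at $w$ when $(w,t)$ is $(k,\eps_*/2)$-flat for all $t\le\tau$.

\section{The homology of a collapsed fiber}\label{sec:fiber}

In this section the manifolds $M_i$ are oriented and have abelian fundamental groups. We first analyze a single level of collapse.

\begin{lemma}\label{lem:level}
Suppose that $(M_i,y_i)\to(\R^k\times K,y)$, where $K$ is compact of dimension $l\ge1$. Let $w$ be a regular point with flat radius $\tau$, and let $w_i\to w$. For a sufficiently large constant $L$, set
\[
 H_i=G(y_i,L),\qquad H_i'=G(w_i,\tau)\subset H_i .
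\]
Then, along a subsequence, one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The group $H_i/H_i'$ has a subgroup of bounded index generated by $l-1$ elements.
\item The space $K$ is a flat $l$-torus, and $H_i/H_i'$ is generated by the classes of elements $g_1,\dots,g_l\in H_i$ with the following property. Let $\varphi_i:B_{L/3}(y_i)\to\R^k\times K$ be smooth maps realizing the convergence, and let $\alpha_1,\dots,\alpha_l$ be the pullbacks of a fixed basis of $H^1(K;\Z)$. Every homomorphism $\xi:H_i\to\Z/N\Z$ that vanishes on $H_i'$ induces the class $\sum_j\xi(g_j)\alpha_j$ on $B_{L/3}(y_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widehat M_i=\widetilde M_i/H_i'$, with deck group $\Lambda_i=\pi_1(M_i)/H_i'$. Take an equivariant limit $(Y,\Lambda)$, so that $Y/\Lambda=\R^k\times K$ and $\Lambda$ is abelian.

Each nontrivial element of $\Lambda_i$ moves a lift of $w_i$ by more than $\tau$. Hence $\Lambda$ is discrete and $Y\to Y/\Lambda$ is an isometry near a lift of $w$. In particular $\dim Y=k+l$. By \ref{L3},
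\[
 Y=\R^k\times\R^a\times K',\qquad a+\dim K'=l .
\]
The action of $\Lambda$ on $\R^a$ has finite kernel, and its image is an abelian crystallographic group, that is, a lattice of translations. So $\Lambda$ is the product of $\Z^a$ and a finite group.

Approximate a finite generating set of $\Lambda$ by elements of $\Lambda_i$. An element of $\Lambda_i$ close to the identity is trivial, so the finitely many defining relations of $\Lambda$ hold for large $i$. We obtain homomorphisms $\Lambda\to\Lambda_i$. For the same reason, their images contain all elements that move the base point by at most $L$, once $i$ is large. If $L$ exceeds the displacements of the generators, the image is exactly $H_i/H_i'$.

If $a<l$, this gives (i). If $a=l$, then $K'$ is a point, $\Lambda=\Z^l$, and $Y\to\R^k\times K$ is the universal covering of the product of $\R^k$ with a flat torus. The group $\pi_1(B_{L/3}(y_i))$ is generated by loops of length at most $L$. The lift of such a loop to $\widehat M_i$ stays close to the lift of its $\varphi_i$-image to $Y$. Therefore the map $\pi_1(B_{L/3}(y_i))\to\Lambda_i$ is the composition of $(\varphi_i)_*$ with $\Z^l\to\Lambda_i$. Let $g_1,\dots,g_l$ represent the images of the basis dual to $\alpha_1,\dots,\alpha_l$. Then (ii) holds.
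\end{proof}

Iterating the lemma gives the main result of this section.

\begin{proposition}\label{prop:fiber}
Suppose that $(M_i,p_i)\to(X,p)$, where $p$ is a regular point with flat radius $\tau$. Set $m=n-\dim X$ and $H_i=G(p_i,\tau)$, and let $F_i$ be a fiber cycle of $(p_i,\tau)$. Then, along a subsequence, one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $m\ge1$, and $H_i$ has a subgroup of bounded index generated by $m-1$ elements.
\item The group $H_i$ is generated by $m$ elements $g_1,\dots,g_m$. For every $N$ and all $\xi_1,\dots,\xi_m\in\Hom(H_i,\Z/N\Z)$, regarded as cohomology classes on $B_{20\tau}(p_i)$,
\begin{equation}\label{eq:det}
 2\,\langle\xi_1\cup\dots\cup\xi_m,[F_i]\rangle=\pm2\det\bigl(\xi_a(g_b)\bigr)
 \quad\text{in }\Z/N\Z .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $k=\dim X$. Choose $\tau_i\to0$ so slowly that $(\tau_i^{-1}M_i,p_i)\to\R^k$ and all pairs $(p_i,t)$ with $\tau_i\le t\le\tau$ are $(k,\eps_*)$-flat. By Lemma~\ref{lem:flat}, replacing $\tau$ by $\tau_i$ changes neither $H_i$ nor, up to sign, $[F_i]$. So we may assume that $X=\R^k$ and $\tau=1$.

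We use induction on $m$. If $m=0$, then \ref{L5} shows that $H_i$ is trivial and that $[F_i]$ is, up to sign, the class of a point. Thus (b) holds. Assume now that $m\ge1$.

\emph{Step 1: the next scale.} By \ref{L4}, there are $y_i\in B_1(p_i)$ such that every limit of $(t_i^{-1}M_i,y_i)$ with $t_i\le1$ splits off $\R^k$. We take
\[
 t_i=\sup\{t\le1:(y_i,t)\text{ is not }(k,\eps_*)\text{-flat}\}.
\]
Then $t_i>0$ because $k<n$, and $t_i\to0$. Write the limit of $(t_i^{-1}M_i,y_i)$ as $\R^k\times K$. The factor $K$ is not a point, since there are non-flat pairs $(y_i,t)$ with $t/t_i\to1$. It is compact, since $(y_i,2t_i)$ is flat and $\eps_*$ is small. Let $l=\dim K\ge1$.

All pairs $(y_i,t)$ with $t_i<t\le1$ are flat. Rescale by $t_i^{-1}$. By Lemma~\ref{lem:flat}, for every fixed $T>1$ we have $H_i=G(y_i,T)$, and $F_i$ may be replaced by a fiber cycle of $(y_i,T)$.

Choose a regular point $w\in\{0\}\times K$ and apply Lemma~\ref{lem:level}. The induction hypothesis applies at $w$, with $m-l$ in place of $m$, to the group $H_i'$ and a fiber cycle $F_i'$. Suppose that we are in case (i) of the lemma, or in case (a) of the induction hypothesis. Combining the two sets of generators, we obtain a subgroup of bounded index in $H_i$ with $m-1$ generators. This is (a).

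\emph{Step 2: the cup product.} In the remaining case $K$ is a torus. Lemma~\ref{lem:level} provides $g_1,\dots,g_l$, and the induction hypothesis provides generators $g_{l+1},\dots,g_m$ of $H_i'$. Together they generate $H_i$.

For large $T$ and $L\gg T$, the $\R^k$-component of $\varphi_i$ is a chart for $(y_i,T)$, and $\varphi_i$ itself is a chart near $w$. We may therefore take
\[
 F_i=\varphi_i^{-1}(\{v\}\times K),\qquad F_i'=\varphi_i^{-1}(v,v')
\]
for a generic point $(v,v')$ near $w$. The class $\alpha_1\cup\dots\cup\alpha_l$ is Poincar\'e dual to $\pm F_i'$ in $F_i$.

A class of degree one satisfies $2\,\xi\cup\xi=0$. Hence both sides of \eqref{eq:det} are multilinear and alternating in $\xi_1,\dots,\xi_m$. By integer row operations on the $m\times(m-l)$ matrix $(\xi_a(g_b))_{b>l}$, we may assume that $\xi_1,\dots,\xi_l$ vanish on $H_i'$. Lemma~\ref{lem:level}(ii) then gives
\[
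 \xi_1\cup\dots\cup\xi_l=\det\bigl(\xi_a(g_b)\bigr)_{a,b\le l}\;\alpha_1\cup\dots\cup\alpha_l .
\]
Consequently,
\begin{align*}
 2\langle\xi_1\cup\dots\cup\xi_m,[F_i]\rangle
 &=\pm\det\bigl(\xi_a(g_b)\bigr)_{a,b\le l}\cdot2\langle\xi_{l+1}\cup\dots\cup\xi_m,[F_i']\rangle\\
 &=\pm2\det\bigl(\xi_a(g_b)\bigr)_{a,b\le l}\cdot\det\bigl(\xi_a(g_b)\bigr)_{a,b>l}.
\end{align*}
The full matrix is block triangular, so this is \eqref{eq:det}.
\end{proof}

\section{Asymptotic cones of constant dimension}\label{sec:constant}

In a $k$-dimensional limit space, sufficiently flat pairs can be connected to one another.

\begin{lemma}\label{lem:connect}
There is $\delta\in(0,\eps_*/2)$ such that, in every limit space of dimension $k$, any two $(k,\delta)$-flat pairs are joined by a chain of $(k,\eps_*/2)$-flat pairs.
\end{lemma}

\begin{proof}
There is $\eps>0$ such that, in a $k$-dimensional limit space, $(y,t)$ is $(k,\eps_*/2)$-flat whenever $B_{t/\eps}(y)$ is $\eps t$-close to a ball in a product $\R^k\times Z$. Otherwise a sequence of $k$-dimensional spaces would converge to $\R^k\times Z$ with $Z$ not a point, contrary to \ref{L2}. Let $\delta$ correspond to $\eps$ in \ref{L4}.

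Given a $(k,\delta)$-flat pair $(x,t)$, we obtain a set of positive measure of points $y\in B_t(x)$ for which $(y,t'')$ is $(k,\eps_*/2)$-flat for all $t''\le t$. Do the same for a second pair $(x',t')$. By \ref{L1}, we can choose the two points $y$ and $y'$ so that they are joined by a geodesic along which all pairs of sufficiently small radius are $(k,\eps_*/2)$-flat. The chain passes from $(x,t)$ to $(y,t)$, descends to a small radius, follows the geodesic, and ascends to $(y',t')$ and $(x',t')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
Let $k$ be the common dimension, and fix $p\in M$. Every asymptotic cone has regular points near its base point. By compactness, there is $\eta>0$ such that for each large $s$ we can choose a $(k,\delta/2)$-flat pair $(x_s,t_s)$ with
\[
 x_s\in B_s(p),\qquad \eta s\le t_s\le s .
\]

We claim that there is $C$ such that, for all large $s$, the pairs $(x_s,t_s)$ and $(x_{2s},t_{2s})$ are joined by a chain of $(k,\eps_*)$-flat pairs whose steps have total length at most $Cs$. If not, take a sequence of counterexamples with $s\to\infty$ and $C\to\infty$. The two pairs converge to $(k,\delta)$-flat pairs in an asymptotic cone. Lemma~\ref{lem:connect} joins these by a finite chain, and approximating that chain in $M$ gives a contradiction.

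Let $s_j=2^js_0$ with $s_0$ large, and lift these chains successively to $\widetilde M$. We obtain lifts $\tilde x_j$ of $x_{s_j}$ with $d(\tilde p,\tilde x_j)\le C's_j$. By Lemma~\ref{lem:flat}, the finitely generated group
\[
 H=G(\tilde x_j,t_{s_j})
\]
does not depend on $j$. An element that moves $\tilde p$ by at most $s_j$ moves $\tilde x_j$ by at most $(2C'+1)s_j$. By \eqref{eq:cosets}, such elements lie in at most $(1+(4C'+2)/\eta)^n$ cosets of $H$. Letting $j\to\infty$ shows that $H$ has finite index in $\pi_1(M)$.
\end{proof}

\section{Necks and their cyclic covers}\label{sec:necks}

Throughout this section, $M$ is noncompact and oriented, and $\pi_1(M)$ is abelian of virtual rank at least $m=n-2$. Fix a ray $\gamma$ starting at $p\in M$, and set
\[
 \rho=d(p,\cdot),\qquad D(s)=\diam\{\rho=s\},\qquad \theta(s)=D(s)/s .
\]
The diameter is measured in $M$. Small balls do not disconnect $M$, so $D$ has a positive lower bound on each compact subinterval of $(0,\infty)$.

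\subsection{The dimension at infinity}

We use three elementary properties of an $(m,N)$-large group. A subgroup of index at most $C$ is $(m,N/C)$-large. If $N\ge2$, the group cannot be generated by $m-1$ elements. If the group is finitely generated, it surjects onto $(\Z/N'\Z)^m$ for some $N'\ge N$.

\begin{lemma}\label{lem:large}
Given $N$ and $\eta\in(0,1]$, the group $G(x,\eta s)$ is $(m,N)$-large for all sufficiently large $s$ and all $x\in B_s(p)$.
\end{lemma}

\begin{proof}
Let $C\ge(7/\eta)^n$ be an integer, and choose a finitely generated $(m,CN)$-large subgroup $A\subset\pi_1(M)$. For large $s$, all words of length at most $C$ in a fixed symmetric generating set of $A$ move $\tilde p$ by at most $s$. They therefore move a nearest lift of $x$ by at most $3s$. By \eqref{eq:cosets}, they represent at most $C$ cosets of $G(x,\eta s)$. If the index of $A\cap G(x,\eta s)$ in $A$ exceeded $C$, these words would represent at least $C+1$ cosets. So the index is at most $C$.
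\end{proof}

\begin{lemma}\label{lem:dim}
Every asymptotic cone of $M$ has dimension one or two.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:fiber} at a regular point of a cone of dimension $k$. By Lemma~\ref{lem:large}, the groups $H_i$ are $(m,N_i)$-large with $N_i\to\infty$. In either alternative they have subgroups of bounded index with at most $n-k$ generators. Hence $n-k\ge m=n-2$. The cone is noncompact, so $k\ge1$.
\end{proof}

\begin{lemma}\label{lem:thin}
Suppose that $H_{n-1}(M;\Z)=0$. If some asymptotic cone has dimension one, then $\liminf_{s\to\infty}\theta(s)=0$.
\end{lemma}

\begin{proof}
If some cone is a half-line, its large spheres are single points, and the conclusion follows. Suppose instead that $s_i^{-1}M\to\R$.

Take a smooth approximation of the coordinate function on $B_{3s_i}(p)$, and a regular level $\Sigma_i$ near zero. This is a closed oriented hypersurface contained in $B_{o(s_i)}(p)$. It has intersection number one with a path joining points $a_i^\pm$ that converge to $\pm1$. Since $\Sigma_i$ bounds a compact chain, one of the points $a_i^\pm$ lies in a bounded component $V_i$ of $M\setminus\Sigma_i$.

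Let $R_i=\sup_{V_i}\rho\ge s_i/2$. In the limit of $(R_i^{-1}M,p)$, the base point cuts off a nonempty bounded open set. By Lemma~\ref{lem:cut} this cone has dimension one. It is not a line, so it is a half-line.
\end{proof}

\subsection{The cross-section of a neck}

We first examine a thin annulus at the scale of its own width.

\begin{lemma}\label{lem:product}
If $\theta(s_i)\to0$, then a subsequence of $(D(s_i)^{-1}M,\gamma(s_i))$ converges to $\R\times K$, where $K$ is compact of diameter one. The functions $(\rho-s_i)/D(s_i)$ converge to the first coordinate. Moreover,
\begin{equation}\label{eq:slow}
 0.9\le D(s')/D(s)\le1.1\qquad\text{for }s\le s'\le s+3D(s),
\end{equation}
whenever $\theta(s)$ is sufficiently small.
\end{lemma}

\begin{proof}
The ray converges to a line, so the limit splits as $\R\times K$. The limit of $(\rho-s_i)/D(s_i)$ is $1$-Lipschitz and equals the first coordinate along this line. Hence it equals that coordinate everywhere.

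A point with $\rho\ge s_i$ is at distance $\rho-s_i$ from $\{\rho=s_i\}$. Thus, for bounded $t\ge0$, the spheres $\{\rho=s_i+tD(s_i)\}$ stay in a bounded region after rescaling, and their limit lies in $\{t\}\times K$. Conversely, every point of $\{t\}\times K$ is a limit of points on these spheres: approximate a point with slightly larger first coordinate and move toward $p$. Taking $t=0$ shows that $K$ is compact of diameter one. Taking $t\in[0,3]$ gives \eqref{eq:slow}.
\end{proof}

Let $S^1$ be the circle of length two. We call $s$ \emph{$\delta$-circular} if the ball of radius $1/\delta$ about $\gamma(s)$ in $D(s)^{-1}M$ admits a pointed $\delta$-approximation to a ball in $\R\times S^1$ with first coordinate $(\rho-s)/D(s)$.

\begin{proposition}\label{prop:circle}
For every $\delta>0$ there is $\eps_0>0$ with the following property. Given $\eps_1\in(0,\eps_0)$, every sufficiently large $s$ with $\eps_1\le\theta(s)\le\eps_0$ is $\delta$-circular.
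\end{proposition}

\begin{proof}
Suppose not. For each $i$ there is then $\eps_{1,i}>0$ such that arbitrarily large $s$ with $\eps_{1,i}\le\theta(s)\le1/i$ fail to be $\delta$-circular. By Lemma~\ref{lem:large}, we can choose such an $s_i$ so large that
\[
 G(x,D(s_i)/i)\ \text{ is $(m,i)$-large for all }x\in B_{2s_i}(p).
\]
Rescale by $D(s_i)^{-1}$, and let $\R\times K$ be the limit given by Lemma~\ref{lem:product}. It suffices to show that $K$ is a circle.

Choose a regular point $w\in\{0\}\times K$, and use the notation of Lemma~\ref{lem:level}, with $y_i=\gamma(s_i)$. The group $H_i'$ is $(m,i)$-large for large $i$. Apply Proposition~\ref{prop:fiber} at $w$. It gives $n-1-\dim K\ge m$, so $\dim K=1$. It also shows that alternative (b) holds, with generators $g_1,\dots,g_m$ of $H_i'$ and a fiber cycle $F_i'$.

Suppose that $K=[0,1]$. Then case (i) of Lemma~\ref{lem:level} holds, so $[H_i:H_i']\le C$. Choose a surjection
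\[
 (\xi_1,\dots,\xi_m):H_i\longrightarrow(\Z/N_i\Z)^m,\qquad N_i\ge i .
\]
The images of $g_1,\dots,g_m$ generate a subgroup of index at most $C$. By the Smith normal form, the greatest common divisor of $N_i$ and $\det(\xi_a(g_b))$ is at most $C$. For $N_i>2C$, formula \eqref{eq:det} gives
\[
 \langle\xi_1\cup\dots\cup\xi_m,[F_i']\rangle\ne0 .
\]
The classes $\xi_a$ are defined on all of $B_{L/3}(y_i)$. Hence $F_i'$ does not bound in that ball.

On the other hand, the convergence is realized by smooth maps
\[
 \varphi_i:B_{L/3}(y_i)\longrightarrow\R\times[0,1]\subset\R^2,
\]
and we may take $F_i'=\varphi_i^{-1}(v)$ for a regular value $v$ near $w$. Consider a generic ray in $\R^2$ that starts at $v$ and is almost parallel to the second axis. It leaves the strip after a bounded distance. Its preimage is therefore a compact oriented manifold with boundary $F_i'$. This contradiction shows that $K$ is a circle.
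\end{proof}

\subsection{Circular necks do not open}

\begin{proposition}\label{prop:open}
If $\liminf_{s\to\infty}\theta(s)=0$, then $\lim_{s\to\infty}\theta(s)=0$.
\end{proposition}

\begin{proof}
Suppose not. Fix a small $\delta>0$. Then fix $\eps_0<1/100$ so small that Proposition~\ref{prop:circle} applies, that \eqref{eq:slow} holds when $\theta(s)\le\eps_0$, and that $\limsup\theta>2\eps_0$. We carry out the following construction for a sequence of values $\eps_1\to0$.

\emph{Step 1: a long annulus.} Start from a very large $s_0$ with $\theta(s_0)\le\eps_1$, and define
\[
 D_j=D(s_j),\qquad s_{j+1}=s_j+D_j
\]
for as long as $\theta(s_j)\le\eps_0$. By \eqref{eq:slow}, consecutive values of $\theta$ differ by a factor less than two. The process stops. Otherwise $s_j\to\infty$, and $\theta\le2\eps_0$ on $[s_0,\infty)$.

Let $J$ be the last index with $\theta(s_J)\le\eps_0$. Discard initial terms so that $s_0$ is the last term with $\theta\le\eps_1$. Then
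\[
 \theta(s_0)\le\eps_1,\qquad \theta(s_J)\ge\eps_0/2,\qquad
 \eps_1/2\le\theta(s_j)\le\eps_0\quad(0\le j\le J).
\]
Since we started far enough out, every $s_j$ is $\delta$-circular.

\emph{Step 2: the cyclic cover.} Set
\[
 U_j=\{s_j<\rho<s_j+\tfrac32D_j\},\qquad o_j=\gamma(s_j+\tfrac34D_j).
\]
The set $U_j$ lies in $B_{3D_j}(\gamma(s_j))$. Approximate the projection to $S^1$ on this ball by a continuous map, and let $z_j\in H^1(U_j;\Z)$ be the pullback of a generator. If $\delta$ is small, then:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $z_j$ takes the value $\pm1$ on a loop in $U_j$, based at $o_j$, of length at most $3D_j$;
\item $z_j$ vanishes on $B_{D_j/10}(o_j)$;
\item $z_j=\pm z_{j+1}$ on $U_j\cap U_{j+1}$.
\end{enumerate}
For (a), join approximations to a fixed finite net in the circle by short geodesics. For (b), the ball maps into a proper arc. For (c), the two approximate product structures have the same first coordinate, up to an affine change. So the two maps to $S^1$ differ by an isometry and a small error.

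By \eqref{eq:slow}, $U_j\cap U_{j'}=\emptyset$ when $|j-j'|\ge2$. After adjusting signs, the Mayer--Vietoris sequence gives a class $z$ on $\mathcal A=\bigcup_jU_j$ that restricts to each $z_j$. Note that $\mathcal A$ contains $\{s_0<\rho\le s_J\}$. Let $\widehat{\mathcal A}\to\mathcal A$ be the infinite cyclic cover defined by $z$, with its Riemannian length metric.

\emph{Step 3: the two ends of the annulus.} We claim the following, as $\eps_1\to0$:
\begin{equation}\label{eq:comparable}
 \text{if $s_j/s_{j'}$ stays in a compact subset of $(0,\infty)$ and $\theta(s_j)\to0$, then $\theta(s_{j'})\to0$.}
\end{equation}
Indeed, in a limit of $(s_j^{-1}M,p)$ the spheres $\{\rho=s_j\}$ shrink to a point that disconnects the space. By Lemma~\ref{lem:cut}, the limit is a line or a half-line. If $\theta(s_{j'})$ stayed bounded below, the limit would contain a ball that, after rescaling, is close to a large ball in $\R\times S^1$. This is impossible.

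Since $\theta(s_0)\to0$ and $\theta(s_J)\ge\eps_0/2$, it follows that $s_J/s_0\to\infty$. Choose indices $a$ and $b$ with
\[
 2s_0\le s_a\le3s_0,\qquad s_J/8\le s_b\le s_J/4 .
\]
By \eqref{eq:comparable} again,
\begin{equation}\label{eq:ends}
 D_a/s_0\longrightarrow0,\qquad \theta(s_b)\ge c>0,
\end{equation}
where $c$ does not depend on $\eps_1$.

\emph{Step 4: counting sheets.} Put
\[
 q=o_b,\qquad t=D_b/10,\qquad R=\rho(q)+t,\qquad h=\rho(o_a),\qquad
 k_*=\lfloor s_0/(3D_a)\rfloor .
\]
Fix a lift $\hat q$ of $q$, and let $y\in B_t(q)$. For each integer $0\le k<k_*$, consider the following path from $q$ to $y$ in $\mathcal A$. Descend along $\gamma$ to $o_a$, and go $k$ times around the loop in (a). Next, follow a minimizing geodesic to the point where a fixed minimizing geodesic from $p$ to $y$ crosses $\{\rho=h\}$; this costs at most $2D_a$. Finally, follow the latter geodesic out to $y$. Since $h\ge2s_0$, the total length is at most
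\begin{equation}\label{eq:length}
 \rho(q)+\rho(y)-2h+(3k+2)D_a\le\rho(q)+\rho(y)-3s_0<2R .
\end{equation}
The lifts of these paths starting at $\hat q$ end at $k_*$ distinct lifts of $y$.

A path from $q$ to $y$ that meets $\{\rho\le\frac54s_0\}$ has length at least $\rho(q)+\rho(y)-\frac52s_0$, which exceeds the bound in \eqref{eq:length}. A path from $q$ to $y$ of length less than $2R$ stays in $\{\rho<2R\}$, and $2R<s_J$. Thus minimizing sequences from $\hat q$ to each of the $k_*$ lifts stay in the preimage of $\{\frac54s_0\le\rho\le2R\}$, which is complete. Each of these lifts is therefore joined to $\hat q$ by a minimizing geodesic of $\widehat{\mathcal A}$ of length less than $2R$.

Let $S$ be the set of all endpoints of such geodesics from $\hat q$. The Bishop--Gromov comparison uses only the curvature along these geodesics, so
\[
 \Vol S\le(2R/t)^n\Vol B_t(\hat q).
\]
The set $S$ covers $B_t(q)$ at least $k_*$ times. By (b), $B_t(\hat q)$ projects injectively to $B_t(q)$. Since $R\le2s_b$, we conclude that
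\[
 k_*\le(2R/t)^n\le(40/\theta(s_b))^n .
\]
By \eqref{eq:ends}, the right side is bounded while $k_*\to\infty$. This is the required contradiction.
\end{proof}

\section{Finite generation and the four-dimensional groups}\label{sec:proofs}

By \cite[Corollary 4]{KW}, the fundamental group of a complete noncompact $n$-manifold with $\Ric\ge0$ has a nilpotent subgroup $\Gamma$ of finite index, all of whose finitely generated subgroups are generated by at most $n$ elements. We fix such a $\Gamma$, and write $Z=Z_1\subset Z_2\subset\cdots$ for its upper central series, with $Z_0=1$. Commutators define embeddings
\begin{equation}\label{eq:central}
 Z_{j+1}/Z_j\hookrightarrow\Hom(\Gamma,Z_j/Z_{j-1}),\qquad j\ge1 .
\end{equation}

\begin{lemma}\label{lem:center}
If $\Gamma$ is not finitely generated, then neither is $Z$.
\end{lemma}

\begin{proof}
The bound on the number of generators implies that $\Hom(\Gamma,B)$ is finite for every finite abelian group $B$. Also, $\Hom(\Gamma,\Z)$ is finitely generated, since it embeds in the dual of a finitely generated subgroup of maximal torsion-free rank in the abelianization. If $Z$ were finitely generated, \eqref{eq:central} would show inductively that every $Z_{j+1}/Z_j$ is finitely generated. Then so would be $\Gamma$.
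\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\pi_1(M)$ is not finitely generated, and let $A$ be an abelian subgroup of virtual rank at least $n-2$. The group $(A\cap\Gamma)Z$ is abelian and has virtual rank at least $n-2$. By Lemma~\ref{lem:center} it is not finitely generated. Replace $M$ by the corresponding cover, and then by an orientable cover of degree at most two. We are now in the setting of Section~\ref{sec:necks}, and $\pi_1(M)$ is still infinitely generated.

Shen and Sormani \cite{SS} proved that a complete noncompact manifold with $\Ric\ge0$ has $H_{n-1}(M;\Z)=0$, unless it is a split or flat normal bundle over a compact totally geodesic submanifold. In the exceptional case $\pi_1(M)$ is finitely generated. Hence $H_{n-1}(M;\Z)=0$.

By Lemma~\ref{lem:dim} and Theorem~\ref{thm:constant}, $M$ has asymptotic cones of dimension one and of dimension two. Lemma~\ref{lem:thin} gives $\liminf\theta=0$, and Proposition~\ref{prop:open} then gives $\theta(s)\to0$. So every asymptotic cone is disconnected by a point. By Lemma~\ref{lem:cut}, all of them have dimension one, a contradiction.
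\end{proof}

For the remaining proofs we recall two facts about growth. If $M$ is noncompact, finitely generated subgroups of $\pi_1(M)$ have polynomial growth of degree at most $n-1$ \cite{Anderson}. By Bass's formula, a finitely generated torsion-free nilpotent group that is not abelian has growth degree at least $b_1+2\ge4$, where $b_1$ is its first Betti number.

\begin{proof}[Proof of Theorem~\ref{thm:four}]
If $M$ is compact, $\pi_1(M)$ is virtually $\Z^k$ with $k\le4$, by Cheeger--Gromoll \cite{CG}. If $M$ is noncompact and $\pi_1(M)$ is finitely generated, the same follows from the growth bounds above. Assume now that $\Gamma$ is not finitely generated. By Theorem~\ref{thm:main}, it has no abelian subgroup of virtual rank two.

\emph{Case 1: $\Gamma$ has an element $g$ of infinite order.} The torsion subgroup $T$ of $Z$ has finite exponent $e$, since otherwise $\langle g\rangle\times T$ would have virtual rank two. By the bound on the number of generators, $T$ is finite. By Lemma~\ref{lem:center}, $Z$ then contains an element of infinite order. As $\Gamma$ contains no $\Z^2$, the quotient $\Gamma/Z$ is a torsion group, and $Z$ has torsion-free rank one.

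The homomorphisms $\Gamma\to Z$ arising in \eqref{eq:central} vanish on $Z$, so they take values in $T$. Thus $Z_2/Z_1$ is finite, and inductively every $Z_{j+1}/Z_j$ with $j\ge1$ is finite. So $Z$ has finite index in $\Gamma$. The subgroup of $e$-th powers has finite index in $Z$ and is torsion-free of rank one. It therefore embeds in $\Q$.

\emph{Case 2: $\Gamma$ is a torsion group.} Being nilpotent, $\Gamma$ is the direct sum of its $p$-subgroups $\Gamma_p$. Only finitely many of these contain $(\Z/p\Z)^2$, since otherwise the direct sum of such subgroups would have virtual rank two. For odd $p$, a finite $p$-group with no subgroup $(\Z/p\Z)^2$ is cyclic. So all but finitely many $\Gamma_p$ embed in $C_{p^\infty}$.

Each remaining $\Gamma_p$ is a nilpotent $p$-group of finite rank. By Chernikov's theorem \cite{Robinson}, it has a subgroup $(C_{p^\infty})^d$ of finite index, and necessarily $d\le1$. Hence a subgroup of finite index in $\Gamma$ embeds in $\bigoplus_pC_{p^\infty}=\Q/\Z$.
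\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
We may assume that $M$ is noncompact. Let $n=3$, and suppose that $\pi_1(M)$ is not finitely generated. By Lemma~\ref{lem:center}, $Z$ is infinite. By the bound on the number of generators, it does not have finite exponent. So it has virtual rank at least one, which contradicts Theorem~\ref{thm:main}.

If $b_1(M)\ge n-2$, then $\pi_1(M)$ has a finitely generated torsion-free nilpotent subgroup with first Betti number at least $n-2$. Its growth degree is at most $n-1$, so it is abelian. It therefore contains $\Z^{n-2}$, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
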